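\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\LL}{\mathfrak L}
\newcommand{\sd}{\mathbf s}
\newcommand{\td}{\mathbf t}
\newcommand{\ex}{\mathbf{ex}}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}

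\title[Cluster structures on prime factors]{Quantum cluster structures on all torus-invariant prime factors of quantum nilpotent algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The prime spectrum of a quantum nilpotent algebra $R$ is stratified by the spectra of finitely many algebras, obtained by factoring out a torus-invariant prime ideal and inverting the homogeneous normal elements. We prove that every one of them is a quantum cluster algebra, equals its upper quantum cluster algebra, and has reddening sequences. The prime ideal is arbitrary and $R$ need not be symmetric. We assume only the usual condition on square roots of the commutation scalars. The proof combines the Qin--Yakimov method of intersecting localizations with a way of transporting cluster monomials to prime factors of any height.
\end{abstract}

\maketitle

\section{Introduction}

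\subsection{Cluster structures on prime factors}
Quantum nilpotent algebras, or CGL extensions, form an axiomatic class of iterated Ore extensions
\begin{equation}\label{eq:R}
R=\K[x_1][x_2;\sigma_2,\delta_2]\cdots[x_N;\sigma_N,\delta_N]
\end{equation}
with an action of a torus $\HH$ (Section \ref{sec:CGL}). Quantum matrices and quantum Schubert cells are examples. Such an algebra has finitely many $\HH$-invariant prime ideals $P$. Let $E_P$ be the set of nonzero homogeneous normal elements of $R/P$, and put
\[
S_P:=(R/P)[E_P^{-1}].
\]
These algebras control the Goodearl--Letzter stratification of the spectrum of $R$ \cite{GL,BG}. They are the quantum counterparts of torus orbits of symplectic leaves. For quantum Schubert cells they are the quantum open Richardson varieties.

Goodearl and Yakimov \cite{GY2} proved that $R$ is a quantum cluster algebra if it is \emph{symmetric} (the generators can also be adjoined in the reverse order) and its scalars satisfy two conditions. This deals with $P=0$ for symmetric $R$, and it led to cluster structures on quantum double Bruhat cells \cite{GY3}. Their method rests on unique factorization, which the factors $R/P$ generally lack.

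The results for $P\ne0$ that we know of come from Lie theory. Lenagan and Yakimov \cite{LY} constructed toric frames for quantum Richardson varieties. Classical cluster structures were built on Richardson and braid varieties of finite type in \cite{CGGLSS,GLSB}, and upper cluster structures in Kac--Moody type in \cite{BY}. Bi \cite{Bi1,Bi2} studies quantizations of these varieties by monoidal categorification. On the Poisson side, exchange matrices of Poisson CGL extensions are studied in \cite{LLM}, and cluster structures on Bott--Samelson charts are constructed in \cite{Ch}. A general CGL extension comes with no Weyl group or canonical basis, and one is left with the following.
\medskip

\noindent{\bf General Problem.} \emph{Is $S_P$ a quantum cluster algebra for every CGL extension $R$ and every $\HH$-prime $P$?}
\medskip

Yakimov \cite[\S1.2]{Y} recently proposed building clusters of the algebras $S_P$ for symmetric $R$, and conjectured that a reordering process gives reddening sequences for them. This raises a second question.
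\medskip

\noindent{\bf Specific Problem.} \emph{Do the algebras $S_P$ have cluster structures with reddening sequences?}
\medskip

We answer both questions affirmatively.

\subsection{Statements of main results}
Write $\sigma_k(x_j)=\lambda_{kj}x_j$ for $j<k$. To speak of toric frames we impose Condition (A) of \cite{GY2}:
\begin{enumerate}
\item[(A)] $\K$ contains square roots of the $\lambda_{kj}$ which generate a group $\Gamma$ with no element of order $2$.
\end{enumerate}
It holds, for instance, if all $\lambda_{kj}$ are powers of a non-root of unity $q$ and $q^{1/2}\in\K$. For a quantum seed $\sd$, let $\cA(\sd)$ and $\cU(\sd)$ be the quantum cluster algebra and upper quantum cluster algebra over $\K$, with all frozen variables inverted.

\begin{thmA}
Let $R$ be a CGL extension satisfying {\rm(A)} and let $P$ be an $\HH$-prime ideal of $R$. There is a quantum seed $\sd_P$ of $\Fract(R/P)$ such that
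\[
S_P=\cA(\sd_P)=\cU(\sd_P).
\]
The image in $S_P$ of each generator $x_k$ is zero or a scalar multiple of a cluster monomial.
\end{thmA}

\begin{thmB}
Every seed mutation equivalent to $\sd_P$ has a reddening sequence.
\end{thmB}

Both theorems are proved in Section \ref{sec:main} by induction on $N$. The starting point is the work of Qin and Yakimov \cite{QY} on quantized coordinate rings of simple groups. They recover an algebra as the intersection of two localizations \cite[Theorem C]{QY}, and they use the order of vanishing along a prime frozen variable to pass a seed to the quotient by that variable \cite[Section 6, Appendix A]{QY}. We adapt both steps. The ingredients are:
\begin{enumerate}
\item The last skew derivation is inner on each relevant prime factor, given by an element $d$. If $d$ is a cluster monomial, an intersection of localizations extends the cluster structure through the last Ore extension (Section \ref{sec:step}).
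\item For the zero ideal, $d$ is a cluster monomial because the frozen indices can be optimized.
\item For other primes we replace the order of vanishing by a valuation of higher rank. It exhibits $d$ as a monomial in a quantum torus containing the prime factor.
\end{enumerate}
The torus in (3) need not come from a seed. The following general criterion closes this gap. Two quantum tori are \emph{linked over $A$} if they are joined by a chain of quantum tori containing $A$ in which each step has the shape of a mutation (Definition \ref{def:link}).

\begin{thmC}
Let $A$ be a noetherian domain with a rational $\HH$-action such that $Z(\Fract A)^\HH=\K$. Let $w\in A$ be a nonzero homogeneous normal element such that $S=A[w^{-1}]$ is graded simple and $S=\cA(\sd)=\cU(\sd)$, with $\sd$ as in Section \ref{sec:seeds}. Suppose that $z\in S$ quasi-commutes with $w$ and is a monomial in a torus linked over $A$ to the torus of $\sd$. Then $z$ is a scalar multiple of a cluster monomial.
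\end{thmC}

\noindent{\bf Remark.} (1) Neither symmetry nor Condition (B) of \cite{GY2} is assumed.

(2) Theorem B gives the existence of reddening sequences. We do not claim that the particular process proposed in \cite{Y} is one, and we do not treat the Poisson analog.

(3) Our recursion parallels the inductive weaves of \cite{CGGLSS} and the deletion--contraction of \cite{GLSB}, but uses no Lie theory.

\subsection*{Conventions}
We write $a\doteq b$ if $a\in\K^\times b$, and say that $a,b$ \emph{quasi-commute} if $ab\doteq ba$. Homogeneous elements are $\HH$-eigenvectors, and graded ideals are $\HH$-stable ideals. We put $[b]_+=\max(b,0)$, coordinatewise for vectors.

\section{Quantum tori and quantum cluster algebras}
Here $\FF$ is a skew field over $\K$ on which $\HH$ acts by automorphisms, with
\begin{equation}\label{eq:rat}
Z(\FF)^\HH=\K .
\end{equation}

\subsection{Tori and valuations}
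A \emph{torus} of $\FF$ is a subalgebra $\TT$ which is a quantum torus on homogeneous generators and has $\Fract\TT=\FF$. Its units are called \emph{monomials}. Modulo scalars they form the lattice $L$ of \emph{exponents}. A proper sublattice of $L$ generates a proper skew subfield of $\FF$.

All \emph{valuations} are $\HH$-invariant, trivial on $\K^\times$, and take values in totally ordered abelian groups. Let $\FF^v$ be the residue skew field of $v$. Let $\TT^v\subset\FF^v$ be the span of the residues of the monomials of value $0$.

\begin{lemma}\label{lem:mono}
Let $z=\sum z_i$ be a sum of monomials of $\TT$ with distinct exponents.
\begin{enumerate}
\item[(a)] $v(z)=\min v(z_i)$ for every valuation $v$.
\item[(b)] If $z$ is homogeneous and quasi-commutes with all monomials, then it is a monomial.
\end{enumerate}
\end{lemma}
\begin{proof}
The group generated by $\HH$ and the conjugations by monomials acts diagonally on $\TT$. By \eqref{eq:rat}, distinct exponents give distinct characters. This proves (b). It also shows that each $z_i$ is a linear combination of translates of $z$. These all have value $v(z)$, which proves (a).
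\end{proof}

So valuations correspond to homomorphisms from $L$ to ordered abelian groups, and $\TT^v$ is a torus of $\FF^v$ with lattice $\ker v$.

Suppose that $\FF^v$ also satisfies \eqref{eq:rat} and that $\nu$ is a valuation of it. Choose a projection $\pi:L\to\ker v$ and order the values of $(v,\nu\pi)$ lexicographically. We denote the resulting valuation by $(v,\nu)$. It is positive wherever $v$ is, and on elements with $v=0$ it is $\nu$ of the residue. Thus $\TT^{(v,\nu)}=(\TT^v)^\nu$ for every torus $\TT$.

\subsection{Quantum seeds}\label{sec:seeds}
Fix a finitely generated group $\Gamma\subset\K^\times$ with no element of order $2$. Fix a homomorphism $\ell:\Gamma\to\mathbb R$ whose kernel is the torsion subgroup.

Let $X_i$, $i\in I$, be free homogeneous generators of a torus of $\FF$ whose commutation scalars are squares of elements of $\Gamma$. Square roots in $\Gamma$ are unique. So there are a unique alternating bicharacter $\Omega:\Z^I\times\Z^I\to\Gamma$ and unique monomials $M(g)$ with
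\[
M(e_i)=X_i,\qquad M(g)M(g')=\Omega(g,g')M(g+g').
\]
A \emph{quantum seed} $\sd$ consists of these data, a subset $\ex\subset I$, and columns $b^k=(b_{ik})_i\in\Z^I$ for $k\in\ex$, such that:
\begin{enumerate}
\item[(S1)] $\Omega(b^k,e_j)=1$ for $j\neq k$, and $\tau_k:=\Omega(b^k,e_k)$ satisfies $\ell(\tau_k)>0$;
\item[(S2)] each $M(b^k)$ has weight zero;
\item[(S3)] the $b^k$ are part of a basis of $\Z^I$.
\end{enumerate}
Computing $\Omega(b^k,b^j)$ in two ways gives $\ell(\tau_k)b_{kj}=-\ell(\tau_j)b_{jk}$, so the principal part is skew-symmetrizable. Hence these are quantum seeds in the sense of \cite[Chapter 2]{GY2}, and in the sense of \cite{BZ} when $\Gamma=q^{\Z/2}$.

The mutation $\mu_k$ changes the matrix by the usual rule and replaces $X_k$ by
\begin{equation}\label{eq:mut}
X_k'=M(-e_k+[b^k]_+)+M(-e_k+[-b^k]_+)=Z(1+Y),
\end{equation}
where $Z=M(-e_k+[-b^k]_+)$ and $Y\doteq M(b^k)$. It preserves (S1)--(S3) and the scalars $\tau_j$.

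The tori $\TT_\td$ of the seeds $\td$ mutation equivalent to $\sd$ are the \emph{cluster tori}, and $\cU(\sd)$ is their intersection. The \emph{cluster monomials} of $\td$ are its $M(g)$ with $g_k\geq0$ for all $k\in\ex$. The cluster monomials of all $\td$ span the subspace that generates $\cA(\sd)$. The Laurent phenomenon \cite[Chapter 2]{GY2} says that $\cA(\sd)\subset\cU(\sd)$.

By \eqref{eq:mut}, a monomial of $\TT_\td$ with $g_k<0$ does not lie in $\TT_{\mu_k\td}$. Hence:
\begin{equation}\label{eq:global}
\text{a monomial of a cluster torus lying in $\cU(\sd)$ is a scalar multiple of a cluster monomial.}
\end{equation}

\subsection{Reddening sequences}
A \emph{tropical point} is a family of vectors $r(\td)\in\mathbb R^\ex$, one for each mutation sequence $\td$, that mutate as frozen rows do:
\[
r'_k=-r_k,\qquad r'_i=r_i+[r_k]_+[b_{ki}]_+-[-r_k]_+[-b_{ki}]_+\quad(i\ne k).
\]
A real valuation $v$ gives the tropical point $r_k=v(M(b^k))$. This follows from the matrix mutation rule and the identity
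\[
v(X_k')=\min\{v(M([b^k]_+)),\,v(M([-b^k]_+))\}-v(X_k).
\]

Let $C^\pm_\td$ be the set of tropical points with $\pm r(\td)\geq0$. We use the sign coherence of $c$-vectors \cite[Corollary 5.5]{GHKK}, applied to the matrix and to its negative, in the following form: each map $r(\td)\mapsto r(\td')$ is linear on $C^\pm_\td$ and sends it into a single closed orthant.

A sequence from $\td$ to $\td'$ is \emph{reddening} if $C^+_\td\subset C^-_{\td'}$. We say that $\sd$ has \emph{property} (R) if $C^+_\td=C^-_{\td'}$ for some $\td,\td'$. The next lemma is essentially due to Muller \cite{Mu} and Cao--Li \cite{CL}.

\begin{lemma}\label{lem:red}
\begin{enumerate}
\item[(a)] If {\rm(R)} holds, then the cones $C^+_\td$ and the cones $C^-_\td$ form the same family. In particular every seed has a reddening sequence.
\item[(b)] Suppose that $0\in\ex$ and that the entries $b_{0i}$, $i\in\ex$, are all $\geq0$ or all $\le0$. If {\rm(R)} holds after freezing $0$, then it holds.
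\end{enumerate}
\end{lemma}
\begin{proof}
If some point is strictly positive at $\td$ and strictly negative at $\td'$, then sign coherence gives both inclusions between $C^+_\td$ and $C^-_{\td'}$.

(a) Let $C^+_\td=C^-_{\td'}$. The linear transition map matches the facet $r_k=0$ with a facet $r_{k'}=0$. Take a point outside the cone and close to an interior point of this facet. It is strictly positive at $\mu_k\td$ and strictly negative at $\mu_{k'}\td'$. So $C^+_{\mu_k\td}=C^-_{\mu_{k'}\td'}$. Since $k\mapsto k'$ is a bijection, we conclude by induction.

(b) Negating the matrix if necessary, assume $b_{0i}\geq0$. By (a), some sequence avoiding $0$ maps the positive orthant of $\mathbb R^{\ex\setminus0}$ onto the negative one. After it, $b_{0i}\leq0$. Start with $r_0=1$ and the other $r_i$ small and positive. After the sequence, $r_0>0$ and the other $r_i$ are negative. Then $\mu_0$ changes only the sign of $r_0$.
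\end{proof}

\section{Quantum nilpotent algebras}\label{sec:CGL}
This section recalls the results on CGL extensions that we use.

\subsection{Prime ideals and prime elements}
The algebra \eqref{eq:R} is a \emph{CGL extension} if a $\K$-torus $\HH$ acts rationally on it by automorphisms so that:
\begin{itemize}
\item the $x_k$ are homogeneous;
\item the $\delta_k$ are locally nilpotent;
\item each $\sigma_k$ is the action of some $h_k\in\HH$ whose eigenvalue on $x_k$ is not a root of unity.
\end{itemize}
From now on we write
\[
R=R'[x;\sigma,\delta],\qquad x=x_N,\qquad h=h_N,\qquad h\cdot x=\lambda x .
\]
Then $\sigma\delta=\lambda\delta\sigma$. A nonzero element $p$ is \emph{prime} if it is normal and $R/pR$ is a domain.

\begin{theorem}\label{thm:known}
Let $R$ be a CGL extension.
\begin{enumerate}
\item[(a)] \cite[Chapters II.5, II.6]{BG} Each $\HH$-prime $P$ is completely prime, and $\Fract(R/P)$ satisfies \eqref{eq:rat}.
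\item[(b)] \cite{LLR} Each nonzero $\HH$-prime contains a homogeneous prime element.
\item[(c)] \cite[Theorem 4.3]{GY1} Up to scalars, the homogeneous prime elements of $R$ arise from those of $R'$ as follows. If $\delta=0$, one adds $x$. If $\delta\neq0$, one of them, say $u$, is replaced by an element $ux-c$ with $c\in R'$.
\end{enumerate}
\end{theorem}

If $w\in E_P$ and $(R/P)[w^{-1}]$ is graded simple, then all of $E_P$ is invertible in this algebra, so it equals $S_P$. By (b), $S_0$ is therefore obtained by inverting the homogeneous prime elements $p$. Let $\nu_p$ be the $p$-adic valuation. Its residue skew field is $\Fract(R/pR)$. Cancelling the primes in a denominator one at a time, as in \cite[Section 5]{QY}, gives
\begin{equation}\label{eq:hartogs}
R=\{z\in S_0\mid \nu_p(z)\geq0\text{ for all }p\}.
\end{equation}

\subsection{Deleting derivations}
Let $C$ be a noetherian domain with an automorphism $\sigma$ and a locally nilpotent $\sigma$-derivation $\delta$ such that $\sigma\delta=\lambda\delta\sigma$. Cauchon \cite[Section 2]{Ca} showed that the powers of $x$ form an Ore set in $C[x;\sigma,\delta]$, and that
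\begin{equation}\label{eq:theta}
\theta(a)=\sum_{n\geq0}\frac{\delta^n\sigma^{-n}(a)}{(1-\lambda)\cdots(1-\lambda^n)}\,x^{-n},\qquad \theta(x)=x
\end{equation}
defines an isomorphism $C[x^{\pm1};\sigma]\to C[x;\sigma,\delta][x^{-1}]$. We extend it to the skew fields of fractions.

When $\sigma$ is the action of $h$, the automorphism $z\mapsto x^{-1}h(z)x$ of $C[x^{\pm1};\sigma]$ acts on $Cx^i$ by $\lambda^i$. Hence
\begin{equation}\label{eq:induced}
\text{every $\HH$-stable ideal of $C[x^{\pm1};\sigma]$ is induced from $C$.}
\end{equation}
So for each $\HH$-prime $P$ of $R$ with $x\notin P$ there is an $\HH$-prime $P^\flat$ of $R'$ such that $\theta$ induces
\[
(R'/P^\flat)[x^{\pm1};\sigma]\simeq(R/P)[x^{-1}].
\]
For a torus $\TT$ of $\Fract(R'/P^\flat)$, let $\Theta_P(\TT)\subset\Fract(R/P)$ be the image of $\TT[x^{\pm1};\sigma]$.

\section{An approach to recognizing cluster monomials}
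This section is devoted to Theorem C.

\subsection{Linked tori}
\begin{definition}\label{def:link}
Two tori of $\FF$ are \emph{adjacent} if they have the form
\[
\TT=\TT^0[Z^{\pm1}],\qquad \TT'=\TT^0[(Zf(Y))^{\pm1}].
\]
Here $\TT^0$ is a subtorus of corank one, and $Z$ is a monomial of $\TT$. The element $Y$ is a central monomial of $\TT^0$ of weight zero with primitive exponent, and $f(Y)$ is a nonempty product of factors $1+\gamma Y$ with $\gamma\in\K^\times$.

Two tori are \emph{linked over} a subalgebra $A$ if they are joined by a chain of tori containing $A$ in which consecutive members are equal or adjacent.
\end{definition}

Adjacency is symmetric, as one sees by using the generator $(Zf(Y))^{-1}$. By \eqref{eq:mut}, the tori $\TT_\td$ and $\TT_{\mu_k\td}$ are adjacent. For $n>0$ we have $(Zf(Y))^n=Z^nf_n(Y)$, where $f_n$ is a product of factors $1+\gamma Y$ and is divisible by $f$. Therefore
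\begin{equation}\label{eq:div}
\sum_nZ^nh_n\in\TT\cap\TT',\quad h_n\in\TT^0\quad\Longrightarrow\quad f(Y)\mid h_n\ \text{ for all }n>0.
\end{equation}

For a valuation $v$, let $\gr_v\TT\subset\gr_v\FF$ be the span of the initial forms of the monomials of $\TT$. By Lemma \ref{lem:mono} it is a quantum torus, and it contains the initial forms of all elements of $\TT$. Its part of degree zero is $\TT^v$.

\begin{lemma}\label{lem:res}
If $\TT,\TT'$ are adjacent, then $\gr_v\TT$ and $\gr_v\TT'$ are equal or adjacent. So are $\TT^v$ and $(\TT')^v$.
\end{lemma}
\begin{proof}
If $v(Y)\neq0$, the initial form of $f(Y)$ is a monomial, and both pairs are equal. Suppose $v(Y)=0$. Then the initial form of $f(Y)$ is $f(\bar Y)$, which gives the first claim.

If all monomials of $\TT$ of value $0$ lie in $\TT^0$, then $\TT^v=(\TT')^v$. Otherwise choose such a monomial $Z_1=mZ^n$, with $m\in\TT^0$ and $n>0$ minimal. Then $\TT^v=(\TT^0)^v[\bar Z_1^{\pm1}]$ and $(\TT')^v=(\TT^0)^v[(\bar Z_1f_n(\bar Y))^{\pm1}]$.
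\end{proof}

\begin{proposition}\label{prop:wall}
Suppose that $S=\cA(\sd)$ is graded simple. If a torus $\TT'\supset S$ is adjacent to $\TT=\TT_\sd$, then $\TT'=\TT_{\mu_k\sd}$ for some $k$.
\end{proposition}
\begin{proof}
For $z=\sum Z^nh_n\in\TT\setminus0$, let $n$ be maximal with $h_n\neq0$. Put $\phi(z)=-n$ and call $h_n$ the top coefficient of $z$. Then $\phi$ extends to a valuation with residue skew field $\Fract\TT^0$.

Each $Y-\gamma$, $\gamma\in\K^\times$, is a central prime element of $\TT^0$, and conjugation by $Z$ permutes these up to scalars. Let $\ord(z)\geq 0$ be the sum over $\gamma$ of the $(Y-\gamma)$-adic orders of the top coefficient. It is additive on products. By \eqref{eq:div},
\begin{equation}\label{eq:ord}
z\in S\setminus 0,\quad\ord(z)=0\quad\Longrightarrow\quad\phi(z)\geq0 .
\end{equation}
In particular $\phi$ vanishes on the frozen variables, which are units of $S$.

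Call a seed $\td$ \emph{generic} if all its variables $X_i$ have $\ord(X_i)=0$ and at least two of them have $\phi(X_i)\neq0$. We claim that if $\td$ is generic, then so is $\mu_l\td$. Write the exchange relation as $X_lX_l'=N_++N_-$. The monomials $N_\pm$ have $\ord(N_\pm)=0$.

If $\phi(N_+)\neq\phi(N_-)$, then clearly $\ord(X_l')=0$. Suppose that $\phi(N_+)=\phi(N_-)$ and $\ord(X'_l)>0$. Then the residue of $N_-^{-1}N_+\doteq M(b^l)$ is congruent to $-1$ modulo some $Y-\gamma$. Choose $i\neq l$ with $\phi(X_i)\ne0$, and put
\[
W=X_i^{-\phi(X_l)}X_l^{\phi(X_i)}.
\]
Then $\phi(W)=0$, and the residue of $W$ is a $(Y-\gamma)$-adic unit. Reducing the relation $M(b^l)W=\tau_l^{2\phi(X_i)}WM(b^l)$ gives $\tau_l^{2\phi(X_i)}=1$, a contradiction. So $\ord(X_l')=0$ in all cases, and $\phi(X'_l)\geq0$ by \eqref{eq:ord}.

Suppose that $\phi$ were nonzero on at most one variable of $\mu_l\td$. Since $N_+$ and $N_-$ have no variable in common, Lemma \ref{lem:mono} would give $\phi(X_l)+\phi(X_l')=\min\phi(N_\pm)=0$. Then $\phi(X_l)=\phi(X'_l)=0$, and $\td$ would not be generic. This proves the claim.

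If $\sd$ were generic, then $\phi\geq0$ on $S$, and $\{z\in S\mid\phi(z)>0\}$ would be a nonzero proper graded ideal. So $\sd$ is not generic. Its variables are units of $\TT$, so they have $\ord=0$. Hence exactly one of them, $X_k$, has $\phi(X_k)\neq0$. Then $\phi(X_k)=1$, $k\in\ex$, and the other variables generate $\TT^0$.

Apply \eqref{eq:div} to $X_k'$. It shows that $f(Y)$ divides the binomial $1+Y_k$ of \eqref{eq:mut}, where $Y_k\doteq M(b^k)$. So $Y_k$ becomes a scalar modulo a linear factor of $f(Y)$. As both exponents are primitive, $Y_k\doteq Y^{\pm1}$. Thus $f(Y)$ is a unit multiple of $1+Y_k$, and $\TT'=\TT_{\mu_k\sd}$.
\end{proof}

\subsection{A proof of Theorem C}
The element $w$ is a unit of $S$, hence a monomial of $\TT_\sd$. Conjugation by $w$ is therefore diagonalizable on $\TT_\sd$, with eigenvalues in $\Gamma$. Replacing $w$ by a power, we may assume that the eigenvalues lie in a torsion-free subgroup.

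Grade $\TT_\sd$ by $\ell$ of the eigenvalue. Both $A$ and $S$ are graded subalgebras. Let $\omega$ be the valuation given by the lowest degree, and let $\ini(a)$ be the lowest component of $a\in\TT_\sd$. The formula $\ini(ab^{-1})=\ini(a)\ini(b)^{-1}$ identifies $\gr_\omega\FF$ with a subalgebra of $\FF=\Fract A$ spanned by eigenvectors of conjugation by $w$.

Let $\TT\supset A$ be any torus. Since $A$ is graded, $\gr_\omega\TT$ is a torus of $\FF$ containing $A$. Its monomials quasi-commute with $w$, so $w$ is a unit in it by Lemma \ref{lem:mono}(b). Hence $\gr_\omega\TT\supset S$.

Now let $\TT_\sd=\TT_0,\dots,\TT_n$ be a linking chain with $z$ a monomial of $\TT_n$. We have $\gr_\omega\TT_0=\TT_\sd$. By Lemma \ref{lem:res} and Proposition \ref{prop:wall}, every $\gr_\omega\TT_i$ is a cluster torus. Finally, $z=\ini(z)$ is a monomial of $\gr_\omega\TT_n$, and \eqref{eq:global} applies. \qed

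\begin{remark}
The hypothesis that $z$ quasi-commutes with $w$ is needed. Let $A$ be a generic quantum plane on $a,b$, graded by total degree, and put $w=ab$ and $Y=ab^{-1}$. The torus generated by $Y$ and $z=a^{-1}(1+Y)$ contains $A$ and is adjacent to the torus $S$. But $z$ is not a monomial of $S$.
\end{remark}

\section{Extending cluster structures through an Ore extension}\label{sec:step}
From now on $R$ satisfies (A), and all seeds use the group $\Gamma$ from that condition.

\begin{definition}
A \emph{cluster presentation} of $R/P$ is a pair $(w,\sd)$, where $w\in E_P$ and $\sd$ is a quantum seed with property (R), such that:
\begin{itemize}
\item $(R/P)[w^{-1}]$ is graded simple and equals $\cA(\sd)=\cU(\sd)$;
\item the image of each $x_k$ is zero or a scalar multiple of a cluster monomial.
\end{itemize}
\end{definition}

In this section $J$ is a $\delta$-stable $\HH$-prime of $R'$, and $A=R'/J$ has a cluster presentation $(w,\sd)$. We put $S=A[w^{-1}]$ and $\FF=\Fract A$, and write $A[x]$ for $A[x;\sigma,\delta]=R/JR$.

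\subsection{The inner element}
Put $(\ad d)(a)=da-\sigma(a)d$.

\begin{lemma}\label{lem:inner}
There is a unique $d=d_J\in\FF$ of the same weight as $x$ with $\delta=\ad d$ on $A$, and it lies in $S$. Exactly two $\HH$-primes of $R$ contract to $J$. They are $JR$ and the kernel $Q_J$ of the map $R\to\FF$, $x\mapsto d$.
\end{lemma}
\begin{proof}
For such an element $d$ we have $(\ad d)(d)=(1-\lambda)d^2$. Applying this to a difference of two solutions gives uniqueness.

The extension of $\delta$ to $\FF$ preserves $S$, hence every cluster torus $\TT$. On $\TT$, write $\delta$ as a finite sum of $\sigma$-derivations of the form $M(g)\mapsto\varphi(g)M(a)M(g)$. Each $M(a)$ has the weight of $x$. Define $\chi$ by $\sigma(M(g))M(a)=\chi(g)M(a)M(g)$. The Leibniz rule gives $\varphi(g+g')=\varphi(g)+\chi(g)\varphi(g')$, so
\[
\varphi(g)(1-\chi(a))=\varphi(a)(1-\chi(g)).
\]
Since $\chi(a)=\lambda\neq1$, this summand is a multiple of $\ad M(a)$. Thus $d$ exists and lies in every cluster torus, so $d\in S$.

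With $y=x-d$ we have $\FF[x;\sigma,\delta]=\FF[y;\sigma]$. By \eqref{eq:induced}, its only $\HH$-stable primes are $0$ and $(y)$.
\end{proof}

We keep the notation $y=x-d$. The next lemma follows the approach of Goodearl and Launois \cite{GoLa}.

\begin{lemma}\label{lem:normal}
Let $n$ be maximal with $\delta^n(w)\neq0$. Then $\hat w:=\theta(w)x^n$ equals $wy^n$ and is a normal element of $A[x]$. Moreover $dw=\lambda^n\sigma(w)d$.
\end{lemma}
\begin{proof}
Let $\sigma(w)=\eta w$. The element $\hat w$ lies in $A[x]$, has leading term $wx^n$, and has nonzero constant term. It satisfies $x\hat w=\eta\hat wx$, and it is normal in $A[x][x^{-1}]$.

Consider the module $A[x]/A[x]x\simeq A$, on which $x$ acts by $\delta$. The kernel of $\hat w$ on it is $\delta$-stable, and $\hat w$ is injective on $\ker\delta$. By local nilpotence, $\hat w$ is injective. Looking at the lowest power of $x$, we see that $r\in A[x][x^{-1}]$ and $\hat wr\in A[x]$ imply $r\in A[x]$. So for each $a\in A$ we have $a\hat w=\hat wr$ with $r\in A[x]$, and $r\in A$ by degree.

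Write $\hat w=\sum z_iy^i$ with $z_i\in\FF$ and $z_n=w$. Then $az_iy^i=z_iy^ir$ for all $i$. Suppose $z_i\neq0$ for some $i<n$, and write $z_iy^i(wy^n)^{-1}=zy^{-k}$ with $z\in\FF$ and $k>0$. This element commutes with $\FF$, so $\sigma^k(z)=z$. It has weight zero, so $\sigma(z)=\lambda^kz$. This is a contradiction, hence $\hat w=wy^n$.

It follows that $\hat w$ is normal in $A[x]$ and that $y\hat w=\eta\hat wy$. Thus $d\hat w=\eta\hat wd$. Since $yd=\lambda dy$, this is the last claim.
\end{proof}

\subsection{The new seed}\label{sec:newseed}
Suppose that $d\doteq M(m)$ is a cluster monomial of $\sd$, and put $\TT=\TT_\sd$. Define $\psi$ by $dM(g)=\psi(g)\sigma(M(g))d$. Then
\[
\delta(M(g)d^j)=(\psi(g)\lambda^{-j}-1)\,\sigma(M(g)d^j)\,d .
\]
So $\delta$ is nilpotent on $M(g)$ if and only if $\psi(g)\in\lambda^{\Z_{\geq0}}$. This holds for every exponent occurring in an element of $A$, and these exponents generate the lattice. Hence there is a valuation $\nu$ with values in $\Z$ such that
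\begin{equation}\label{eq:nu}
dM(g)=\lambda^{\nu(g)}\sigma(M(g))\,d,\qquad\nu(d)=-1,\qquad A\subset\TT^0[d^{-1}],
\end{equation}
where $\nu(g)=\nu(M(g))$ and $\TT^0$ is the subtorus with lattice $\ker\nu$. By Lemma \ref{lem:normal}, $\nu(w)=n$. Also $n\geq1$, because $d\in A[w^{-1}]$.

The derivation $\delta$ is locally nilpotent on $\TT^0[d^{-1}]$ and kills $\TT^0$. So \eqref{eq:theta} gives
\begin{equation}\label{eq:thetad}
\theta|_{\TT^0}=\mathrm{id},\qquad\theta(d^{-1})=d^{-1}-x^{-1}=d^{-1}yx^{-1}.
\end{equation}
The eigenvalues of $\sigma$ on monomials are squares in $\Gamma$, and $\lambda$ is one of them. Let $\epsilon=-\operatorname{sign}\ell(\lambda)$. Taking $g=b^k$ in \eqref{eq:nu} gives $\tau_k^{-2m_k}=\lambda^{\nu(b^k)}$. Hence
\begin{equation}\label{eq:sign}
m_k\text{ is a positive multiple of }\epsilon\,\nu(b^k)\qquad(k\in\ex).
\end{equation}

We now homogenize the seeds, as in \cite{GLS}. For each $\td$ mutation equivalent to $\sd$, extend $M$ to $\Z^I\oplus\Z e_0$ by $M(e_0)=\zeta y^{-1}$. The scalar $\zeta$ is chosen below. Put $\hat g=g-\nu(g)e_0$. Let $\td^\nu$ be the seed with variables $M(\hat e_i)$, the frozen variable $M(e_0)$, and the same column vectors
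\[
b^k=\sum_ib_{ik}\hat e_i+\nu(b^k)e_0 .
\]
By (S2), $\Omega(b^k,e_0)=1$, so this is a quantum seed. Its torus is $\TT_\td[y^{\pm1}]$.

Put $g_\pm=-e_k+[\pm b^k]_+$. Then $\nu(g_\pm)-[\pm\nu(b^k)]_+=\nu(X_k')$. So mutating $\td^\nu$ at $k$ produces the variable $\sum_\pm M(g_\pm-\nu(X'_k)e_0)$. Since the row $(\nu(b^k))_k$ is a tropical point, we get
\begin{equation}\label{eq:homog}
\mu_k(\td^\nu)=(\mu_k\td)^\nu .
\end{equation}

Define $\hat\sd$ by making the index $0$ of $\sd^\nu$ mutable, with column
\[
b^0=-\epsilon\,\hat m=-\epsilon(m+e_0).
\]
By \eqref{eq:nu}, the monomial $M(\hat m)\doteq dy^{-1}$ commutes with all $M(\hat g)$. It has weight zero, and $\Omega(b^0,e_0)^2=\lambda^{-\epsilon}$. So (S1)--(S3) hold. Since $m_k\geq 0$, \eqref{eq:sign} and Lemma \ref{lem:red}(b) show that $\hat\sd$ has property (R).

Let $\hat m^-=\sum_i[-m_i]_+\hat e_i$, which involves only frozen indices. Mutation at $0$ gives
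\[
X_0'=M(-e_0+\hat m^-)\,(1+\gamma\,\zeta\,dy^{-1}),
\]
where $\gamma\in\K^\times$ does not depend on $\zeta$. We choose $\zeta=(\gamma\lambda)^{-1}$. As $y(1+\lambda^{-1}dy^{-1})=x$, this gives $X_0'\doteq M(\hat m^-)\,x$. So $x$ is a scalar multiple of a cluster monomial. The monomials $M(\hat g)$ generate the same torus as $\TT^0$ and $d^{-1}y$. By \eqref{eq:thetad},
\begin{equation}\label{eq:cauchon}
\TT_{\mu_0\hat\sd}=\theta(\TT)[x^{\pm1}]=\Theta_{JR}(\TT).
\end{equation}

\subsection{Intersection of localizations}
\begin{proposition}\label{prop:step}
Suppose that $d$ is zero or a scalar multiple of a cluster monomial of $\sd$.
\begin{enumerate}
\item[(a)] $(w,\sd)$ is a cluster presentation of $R/Q_J$.
\item[(b)] $R/JR$ has a cluster presentation whose cluster tori include $\Theta_{JR}(\TT_\sd)$ and all $\TT_\td[y^{\pm1}]$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The algebra $R/Q_J$ is generated by $A$ and $d$ inside $S$. The element $w$ is normal in it by Lemma \ref{lem:normal}.

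(b) If $d=0$, adjoin $x$ to $\sd$ as a frozen variable with zero row, replace $w$ by $wx$, and use \eqref{eq:induced}.

Let $d\neq0$. We show that $(\hat w,\hat\sd)$ is a cluster presentation. The statement about tori then follows from \eqref{eq:homog} and \eqref{eq:cauchon}. Put $\hat S=A[x][\hat w^{-1}]$, so that
\[
\hat S[x^{-1}]=\theta(S)[x^{\pm1}].
\]

\emph{$\hat S$ is graded simple.} A graded prime of $A[x]$ containing $x$ contains $\delta(A)$. It then contains $\hat w$, since $n\geq1$. So every graded prime of $\hat S$ survives in $\hat S[x^{-1}]$, which is graded simple by \eqref{eq:induced}.

\emph{$\hat S\subset\cA(\hat\sd)$.} By \eqref{eq:global}, the unit $w$ of $S$ is a monomial in the frozen variables of $\sd$. So $\hat w=wy^{\nu(w)}$ is a monomial in the frozen variables of $\hat\sd$. We have already dealt with $x$. For $k<N$, a nonzero image of $x_k$ is a multiple of a cluster monomial $M(g)$ of some $\td$, with $\nu(g)\geq0$. Then $M(g)=M(\hat g+\nu(g)e_0)$ is a cluster monomial for $\hat\sd$ by \eqref{eq:homog}.

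\emph{$\cU(\hat\sd)\subset\hat S$.} Let $z\in\cU(\hat\sd)$. By \eqref{eq:homog} and \eqref{eq:cauchon},
\[
z\in\bigcap_\td\TT_\td[y^{\pm1}]=S[y^{\pm1}],\qquad z\in\theta(\TT)[x^{\pm1}].
\]
We may multiply $z$ by a high power of $\hat w=wy^n=\theta(w)x^n$. After doing so,
\[
z\in S[y]=\bigoplus_{i\geq0}Sx^i,\qquad z\in\theta(\TT^0[d^{-1}])[x^{\pm1}]=\bigoplus_{i\in\Z}\TT^0[d^{-1}]x^i .
\]
So the coefficients of $z$ as a polynomial in $x$ lie in $C=S\cap\TT^0[d^{-1}]$. This algebra is stable under $\sigma^{\pm1}$ and $\delta$, and $\delta$ is locally nilpotent on it. By \eqref{eq:theta} and induction on the order of nilpotence,
\[
C\subset\sum_i\theta(C)x^i\subset\hat S[x^{-1}].
\]
Multiplying by a further power of $\hat w$, we obtain
\[
z\in A[x][x^{-1}]\cap\FF[x]=A[x].
\]
The Laurent phenomenon now gives $\hat S=\cA(\hat\sd)=\cU(\hat\sd)$.
\end{proof}

\section{Quantum cluster structures on prime factors}\label{sec:main}
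Theorems A and B follow from a stronger statement, which is better suited to induction.

Let $A$ be an $\HH$-prime factor of a CGL extension and let $P$ be an $\HH$-prime of $A$. A valuation $v$ of $\Fract A$ is \emph{adapted to $P$} if
\[
v(A)\geq0,\qquad P=\{a\in A\mid v(a)>0\},\qquad(\Fract A)^v=\Fract(A/P).
\]
By Lemma \ref{lem:res}, the map $\TT\mapsto\TT^v$ then sends tori linked over $A$ to tori linked over $A/P$.

Given a cluster presentation of $R/P$, let $\LL_P$ be the set of tori linked over $R/P$ to its cluster tori.

\begin{theorem}\label{thm:ind}
One can choose cluster presentations $(w_P,\sd_P)$ of all the factors $R/P$ so that:
\begin{enumerate}
\item[(i)] for each homogeneous prime element $p$ of $R$, the tropical point of $\nu_p$ lies in a cone $C^+_\td$ of $\sd_0$;
\item[(ii)] for each $P$, some valuation of $\Fract R$ is adapted to $P$;
\item[(iii)] if $v$ is adapted to $P$ and $\TT\in\LL_0$, then $\TT^v\in\LL_P$.
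\end{enumerate}
\end{theorem}

The case $R=\K$ is trivial. For the rest of the section we assume the theorem for $R'$, and denote its classes of tori by $\LL'_J$. For each $\HH$-prime $P$ of $R$, the contraction $J=P\cap R'$ is a $\delta$-stable $\HH$-prime. By Lemma \ref{lem:inner}, $P$ is $JR$ or $Q_J$. Note that $x\in P$ if and only if $P=Q_J$ and $d_J=0$.

\subsection{Adapted valuations}
\begin{lemma}\label{lem:exist}
Statement {\rm(ii)} holds for $R$.
\end{lemma}
\begin{proof}
If $x\notin P$, take $v'$ adapted to $P^\flat$ and set $v(\sum\theta(a_i)x^i)=\min v'(a_i)$. If $x\in P$, then $R/JR=(R'/J)[x;\sigma]$. Take $v$ adapted to $JR$, and form $(v,\nu)$ with $\nu$ the $x$-adic valuation.
\end{proof}

\subsection{The inner elements are cluster monomials}
Suppose first that $\delta\neq0$ and $J=0$. Let $u$ and $c$ be as in Theorem \ref{thm:known}(c). The $\HH$-prime $(ux-c)R$ meets $R'$ in $0$, so it is $Q_0$, and $d_0=u^{-1}c$. Since $ux-c$ is prime, $c\notin uR'$. Thus
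\[
\nu_u(d_0)=-1,\qquad\nu_p(d_0)\geq0\ \text{ for the other homogeneous primes $p$ of $R'$}.
\]

\begin{lemma}\label{lem:zero}
Let $\delta\neq0$.
\begin{enumerate}
\item[(a)] For each seed $\td$ of $R'$ there is a unique exponent $m=m^\td$ such that $M(m)$ has the weight of $x$, $\nu_u(m)=-1$, and $M(m)M(g)=\sigma(M(g))M(m)$ for all $g\in\ker\nu_u$. It occurs in $d_0$, and all other exponents of $d_0$ have $\nu_u\geq0$.
\item[(b)] $d_0$ is a scalar multiple of a cluster monomial, and the valuation $\nu$ of \eqref{eq:nu} is $\nu_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The valuation ring of $\nu_u$ consists of the fractions $b^{-1}a$ with $a,b\in R'$ and $b\notin uR'$. So it is $\delta$-stable. Thus $\nu_u((\ad d_0)M(g))\geq0$ for $g\in\ker\nu_u$, and each exponent of $d_0$ of value $-1$ has the stated properties. The difference of two such exponents gives a central element of weight zero in $\Fract(R'/uR')$. By \eqref{eq:rat}, the difference is zero.

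(b) The lattice is $\ker\nu_u\oplus\Z m$. So $M(m)$ and $\nu_u$ satisfy the first relation in \eqref{eq:nu}, and hence \eqref{eq:sign}. By (i) for $R'$ and Lemma \ref{lem:red}(a), we can choose $\td$ with $\epsilon\nu_u(b^k)\geq0$ for all $k$. Then $M(m)$ is a cluster monomial.

Write $d_0=\xi M(m)+a$ with $\nu_u(a)\geq0$. By Lemma \ref{lem:mono}, $\nu_p(a)\geq0$ for all $p$. So $a\in R'$ by \eqref{eq:hartogs}.

Suppose $a\neq0$. Grade $\TT_\td$ by $\nu_u$, and let $a_+$ be the highest component of $a$. Its degree is at least $0$, while $M(m)$ has degree $-1$. So the highest component of $\delta^j(a)$ is
\[
(1-\lambda)\cdots(1-\lambda^j)\,a_+^{\,j+1}\neq0
\]
for every $j$. This contradicts local nilpotence. Hence $a=0$.
\end{proof}

\begin{proposition}\label{prop:d}
For every $\delta$-stable $\HH$-prime $J$ of $R'$, the element $d_J$ is zero or a scalar multiple of a cluster monomial.
\end{proposition}
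\begin{proof}
We may assume $\delta\neq0$. By Lemma \ref{lem:exist}, there is a valuation $\hat v$ of $\Fract R$ adapted to $Q_J$. Let $v$ be its restriction to $\Fract R'$. Since $\Fract(R/Q_J)=\Fract(R'/J)$, the valuation $v$ is adapted to $J$.

By \eqref{eq:nu} we have $\delta(u)\doteq ud_0$. On the other hand, $\delta(u)=xu-\sigma(u)x$ and $\hat v(x)\geq0$. Therefore $v(d_0)\geq0$. We may thus take residues in the identity $\delta=\ad d_0$ on $R'$. By the uniqueness in Lemma \ref{lem:inner}, the residue of $d_0$ is $d_J$.

By Lemma \ref{lem:zero}, $d_0$ is a monomial of some $\TT\in\LL'_0$. So either $d_J=0$, or $d_J$ is a monomial of $\TT^v$. We have $\TT^v\in\LL'_J$ by (iii) for $R'$. By Lemmas \ref{lem:inner} and \ref{lem:normal}, $d_J$ lies in $(R'/J)[w_J^{-1}]$ and quasi-commutes with $w_J$. Now Theorem C applies.
\end{proof}

For each $J$, replace the seed of $R'/J$ by a mutation equivalent one in which $d_J$ is zero or a monomial. Proposition \ref{prop:step} then provides cluster presentations of all factors $R/P$. It remains to verify (i) and (iii) for them.

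\subsection{Completion of the induction}
\begin{lemma}\label{lem:Theta}
If $x\notin P$, then $\Theta_P(\LL'_{P^\flat})\subset\LL_P$.
\end{lemma}
\begin{proof}
Elements of weight zero commute with $x$ in the skew Laurent extension. So $\Theta_P$ sends tori linked over $R'/P^\flat$ to tori linked over $R/P$, and it suffices to check the claim for one torus. For $P=JR$ we have $P^\flat=J$, and the claim is part of Proposition \ref{prop:step}(b).

Let $P=Q_J$ with $d=d_J\neq0$, and use the notation $\TT$, $\TT^0$, $\nu$ of Section \ref{sec:newseed}. In $R/P$ we have $x=d$. By \eqref{eq:thetad}, the map $R'\to(R/P)[x^{-1}]$ induced by $\theta$ is the composition
\[
R'\longrightarrow\TT^0[d^{-1}]\longrightarrow\TT^0,\qquad d^{-1}\longmapsto0 .
\]
Its kernel is $P^\flat$. So $P^\flat/J$ is the set of elements of $R'/J$ with $\nu>0$.

The skew field $\Fract\TT$ is the skew field of rational functions in $d$, both over $\Fract(R'/P^\flat)$ and over $\Fract\TT^0$. Comparing leading coefficients shows that these two skew fields coincide. Thus $\nu$ is adapted to $P^\flat/J$, and
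\[
\Theta_P(\TT^\nu)=\TT^0[d^{\pm1}]=\TT\in\LL_P .
\]

It remains to see that $\TT^\nu\in\LL'_{P^\flat}$. Take $v$ adapted to $J$ and $\TT_1\in\LL'_0$. Then $(v,\nu)$ is adapted to $P^\flat$. By (iii) for $R'$, the torus $\TT$ is linked to $\TT_1^v$. Hence $\TT^\nu$ is linked to $\TT_1^{(v,\nu)}$, which lies in $\LL'_{P^\flat}$ by (iii) again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ind}]
(iii) Since $\TT\mapsto\TT^v$ preserves linkage, it suffices to treat one torus of $\LL_0$. Let $\TT$ be a cluster torus of $R'$.

Suppose $x\notin P$. Then $v(x)=0$. The valuation $v'=v\circ\theta$ of $\Fract R'$ is nonnegative on $R'$ and positive exactly on $P^\flat$. The residue torus of $\Theta_0(\TT)$ is $\TT^{v'}[x^{\pm1};\sigma]$. Its skew field of fractions is $\Fract(R/P)$, that is, the skew field of rational functions in $x$ over $\Fract(R'/P^\flat)$. Comparing leading coefficients shows that $v'$ is adapted to $P^\flat$. By induction and Lemma \ref{lem:Theta},
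\[
\Theta_0(\TT)\in\LL_0,\qquad\Theta_0(\TT)^v=\Theta_P(\TT^{v'})\in\LL_P .
\]

Suppose $x\in P$. Then $R/P=R'/J$ and $\LL_P=\LL'_J$, and the restriction of $v$ to $\Fract R'$ is adapted to $J$. The torus $\TT[y^{\pm1}]$, with $y=x-d_0$, lies in $\LL_0$. Its residue torus contains $\TT^v$ and has the same skew field of fractions. So it equals $\TT^v$, which lies in $\LL'_J$.

(i) By Lemma \ref{lem:red}(a), it suffices to find a seed in which the numbers $\nu_p(M(b^k))$ are all $\geq0$ or all $\leq0$.

If $\delta=0$, the old primes keep their tropical points and $x$ has the zero point. Let $\delta\neq0$. For $p=ux-c=uy$, the valuation $\nu_p$ vanishes on $\Fract R'$. So at most one of the numbers is nonzero in the seed $\hat\sd$.

Now let $p\neq u$ be a homogeneous prime of $R'$. Then $\nu_p$ extends the $p$-adic valuation of $R'$, and $\nu_p(y)=0$. By (i) for $R'$ and Lemma \ref{lem:red}(a), choose a seed $\td$ of $R'$ with $\epsilon\nu_p(M(b^k))\leq0$ for all $k$. Apply the mutation sequence leading to $\td$ to the seed $\hat\sd$. By \eqref{eq:homog}, we obtain $\td^\nu$ together with a column $b^0$, and the old monomials $M(b^k)$ are those of $\td$.

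Since $b_{00}=0$, we can write $b^0=-\epsilon\hat g$ for an exponent $g$ of $\td$. As $M(\hat g)$ has weight zero, $\sigma$ acts on $M(g)$ by $\lambda^{-\nu(g)}$. Hence
\[
\lambda^{-\epsilon}=\tau_0^2=\Omega(b^0,e_0)^2=\lambda^{\epsilon\nu(g)} .
\]
So $\nu(g)=-1$, and $M(g)$ has the weight of $x$. By (S1), $M(\hat g)\doteq M(g)y^{-1}$ commutes with $M(g')$ for all $g'\in\ker\nu$. These are the conditions of Lemma \ref{lem:zero}(a), so $g=m^\td$. This exponent occurs in $d_0$, and therefore
\[
-\epsilon\,\nu_p(M(b^0))=\nu_p(M(m^\td))\geq\nu_p(d_0)\geq0 .
\]
All the numbers thus have the same weak sign, which proves (i). Statement (ii) is Lemma \ref{lem:exist}.
\end{proof}

\noindent\emph{Proof of Theorems A and B.} By Theorem \ref{thm:ind}, $R/P$ has a cluster presentation $(w_P,\sd_P)$. The algebra $(R/P)[w_P^{-1}]$ is graded simple, so it equals $S_P$. This gives Theorem A. The seed $\sd_P$ has property (R), so Theorem B follows from Lemma \ref{lem:red}(a). \qed

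\end{document}
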